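\documentclass{amsart}
\usepackage{amssymb, amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Unit equations with almost exponentially many solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11D45, 11D61; Secondary 11R27, 11R58}

\keywords{Unit equations, $S$-units, multiquadratic fields}

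\begin{abstract}
Let $u(r)$ be the largest number of solutions that the equation $x_1+x_2=1$ can have in a group of nonzero complex numbers of rank $r$. Beukers and Schlickewei proved that $u(r)$ is at most exponential in $r$, and Konyagin and Soundararajan proved that $u(r)\ge \exp(r^{2-\sqrt2-o(1)})$. In this article, we show that $u(r)\ge \exp(r/(\log r)^5)$ for all large $r$, so that $\log u(r)=r^{1+o(1)}$. The examples are groups of $S$-units of real multiquadratic fields. We also prove exponential lower bounds, optimal up to the constant in the exponent, for unit equations in four or more variables and for the equation in two variables in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated subgroup of $\cc^{\times}$. For an integer $k\ge2$, the {\it unit equation} in $k$ variables over $\Gamma$ is
\begin{equation} \label{unit}
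x_1+x_2+\dots+x_k=1 \qquad (x_1,x_2,\dots,x_k\in\Gamma).
\end{equation}
A solution is {\it nondegenerate} if no nonempty subsum of the left side vanishes. We write $u_k(r)$ for the largest number of nondegenerate solutions of \eqref{unit} over all $\Gamma$ of rank at most $r$, and we put $u(r)=u_2(r)$. The classical example is the group of $S$-units of a number field $K$, where $S$ is a set of $s$ places containing the archimedean ones. This group has rank $s-1$. Many diophantine problems, such as Thue--Mahler equations and the enumeration of elliptic curves with good reduction outside $S$, reduce to the case $k=2$, and so one would like to know how fast $u(r)$ grows.

The known upper bounds are exponential. Evertse proved in \cite{ev} that $x_1+x_2=1$ has at most $3\cdot 7^{[K:\q]+2s}$ solutions in $S$-units, and the theorem of Beukers and Schlickewei \cite{bs} gives $u(r)\le 2^{16r+8}$. Evertse, Schlickewei and Schmidt \cite{ess} showed that $\log u_k(r)=O(r)$ for each fixed $k$. Koymans and Pagano \cite{kp} proved an exponential bound for $k=2$ in characteristic $p$, where the solutions which are $p$-th powers have to be discarded.

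The lower bounds for $k=2$ are much smaller. Erd\H{o}s, Stewart and Tijdeman \cite{est} found $S$-unit equations over $\q$ with $\exp((4+o(1))\sqrt{s/\log s})$ solutions, and it is conjectured in their paper that the maximum over $\q$ is $\exp(s^{2/3+o(1)})$. Konyagin and Soundararajan \cite{ks} obtained $\exp(s^{\beta})$ solutions, again over $\q$, for any $\beta<2-\sqrt2=0.585\cdots$. We do not know of a better lower bound for $u(r)$ in the literature. For $k$ variables, Evertse, Moree, Stewart and Tijdeman \cite{emst} obtained $\exp(s^{1-1/k+o(1)})$ solutions. Recently, Bloom, Sawin, Schildkraut and Zhelezov \cite{bssz} used number fields of large degree to obtain exponentially many solutions when the number of variables is sufficiently large.

In Section 2, we prove that for any $\kappa>2+2\sqrt2=4.828\cdots$ and all sufficiently large $r$,
$$
u(r)\ge \exp\left(\frac{r}{(\log r)^{\kappa}}\right).
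$$
Hence $\log u(r)=r^{1+o(1)}$. The groups that we use are groups of $S$-units, so the exponents in the bounds of Evertse and of Beukers and Schlickewei are both best possible up to a power of a logarithm. We are not able to remove this power for $k=2$ or $k=3$. In Section 3, we show that $\log u_k(r)$ has the exact order $r$ for every $k\ge4$. In Section 4, we show that the bound of Koymans and Pagano has the correct order in every positive characteristic.

Our counting argument is that of Konyagin and Soundararajan: one finds many pairs of smooth numbers which are congruent to a smooth modulus, and then selects a popular quotient. We apply it to ideals of a field of large degree. The idea of letting the degree grow, and of paying for the class group by the pigeonhole principle, comes from the disproof of the unit distance conjecture by OpenAI (see \cite{al} and \cite{saw}). The counting argument needs so many prime ideals of small norm that the class field towers of those papers do not suffice for two variables. The point of Section 2 is that multiquadratic fields do suffice. All their primes have residue degree at most two, while the logarithm of their root discriminant is only slightly larger than the logarithm of their degree.

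We use the following notation. In Sections 2 and 3, $K$ is a totally real number field of degree $n$, regarded as a subfield of $\rr$. Its ring of integers is $\cO_K$ and its discriminant is $\Delta$. All ideals are nonzero, and $N\fa$ is the absolute norm of a fractional ideal $\fa$. For $\alpha\in K$, the largest absolute value of a conjugate of $\alpha$ is denoted by $\|\alpha\|$. The cardinality of a finite set $A$ is denoted by $|A|$.

Let $q_1=5<q_2<q_3<\cdots$ be the primes congruent to $1$ modulo $4$. The prime number theorem for arithmetic progressions gives $q_d=O(d\log d)$ for $d\ge2$. Suppose that $K/\q$ is a Galois extension of $2$-power degree which is unramified outside $q_1,\dots,q_d$. Then all ramification is tame, and hence
\begin{equation} \label{disc}
\Delta\le (q_1q_2\cdots q_d)^n \quad\text{and}\quad \log\Delta=O(nd\log d)
\end{equation}
with an absolute implied constant.

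\section{Unit equations in two variables}

In this section, we prove the lower bound for $u(r)$. We begin with two standard facts from the geometry of numbers, with the dependence on the field made explicit.

\begin{lem} \label{lemgen}
Let $\cF$ be a nonempty finite set of fractional ideals of $K$. There are an integral ideal $\fb$ with $N\fb\le\sqrt\Delta$ and a subset $\cF'\subseteq\cF$ with $|\cF'|\ge |\cF|/(2^n\Delta)$ such that, for each $\fa\in\cF'$, the ideal $\fa\fb$ has a generator $\alpha$ with $\|\alpha\|^n\le N\fa\cdot\sqrt\Delta$.
\end{lem}

\begin{proof}
The real embeddings of $K$ map $\fa\in\cF$ onto a lattice in $\rr^n$ of covolume $N\fa\cdot\sqrt\Delta$. By Minkowski's theorem, there is a nonzero $\alpha\in\fa$ with $\|\alpha\|^n\le N\fa\cdot\sqrt\Delta$. The ideal $(\alpha)\fa^{-1}$ is integral and has norm at most $\sqrt\Delta$. The number of such ideals is at most
$$
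\sum_{\fb}\frac{\Delta}{(N\fb)^2}=\Delta\,\zeta_K(2)\le\Delta\,\zeta(2)^n\le 2^n\Delta .
$$
We take for $\fb$ the one which occurs most often.
\end{proof}

\begin{lem} \label{lembox}
For any $U>0$, there are at most $(3U)^n$ nonzero elements $w\in\cO_K$ with $\|w\|\le U$.
\end{lem}

\begin{proof}
Every nonzero $w\in\cO_K$ satisfies $\|w\|\ge1$, so we may assume that $U\ge1$. For the same reason, the open cubes of side $1$ in $\rr^n$ centered at the elements in question are disjoint. They lie in a cube of side $2U+1\le3U$.
\end{proof}

Let $\cA$ and $\cM$ be nonempty finite sets of integral ideals of $K$ such that each ideal in $\cA$ is coprime to each ideal in $\cM$. Let $X,Y,Z\ge1$ be real numbers such that
\begin{equation} \label{norms}
N\fa\le X \ \ (\fa\in\cA) \qquad\text{and}\qquad Z\le N\fm\le Y \ \ (\fm\in\cM).
\end{equation}
Let $S_0$ consist of the archimedean places and of the primes which divide some ideal in $\cA\cup\cM$.

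We apply Lemma \ref{lemgen} to $\cA$ and to $\{\fm^{-1}:\fm\in\cM\}$, and we choose one generator for each of the resulting ideals. This gives integral ideals $\fb,\fc$ of norm at most $\sqrt\Delta$, a set $A$ of nonzero elements of $\cO_K$, a subset $\cM'\subseteq\cM$, and elements $\nu_{\fm}\in K^{\times}$ for $\fm\in\cM'$, with the following properties:
\begin{enumerate}
\item[(P1)] $|A|\ge|\cA|/(2^n\Delta)$ and $|\cM'|\ge|\cM|/(2^n\Delta)$;
\item[(P2)] each $\alpha\in A$ generates $\fa\fb$ for some $\fa\in\cA$, distinct elements of $A$ generate distinct ideals, and $\|\alpha\|^n\le X\sqrt\Delta$;
\item[(P3)] $\nu_{\fm}$ generates $\fm^{-1}\fc$, and $\|\nu_{\fm}\|^n\le\sqrt\Delta/Z$.
\end{enumerate}
The product $\alpha\nu_{\fm}$ generates $\fa\fm^{-1}\fb\fc$. Since $\fa$ and $\fm$ are coprime, we also have the following:
\begin{enumerate}
\item[(P4)] the product $\alpha\nu_{\fm}$ determines both $\alpha\in A$ and $\fm\in\cM'$, and the quotient of any two such products is an $S_0$-unit.
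\end{enumerate}

The next proposition carries the argument of \cite{ks} over to $K$.

\begin{prop} \label{proptwo}
Assume that $|\cA|\ge2^{n+1}\Delta Y$. Then there is a set of places $S\supseteq S_0$ with
$$
|S|\le|S_0|+\log_2(2^n\Delta^2X)
$$
such that the number of solutions of $x_1+x_2=1$ in $S$-units is at least
$$
\frac{1}{2\cdot48^n\Delta^4}\cdot\frac{Z}{Y}\cdot\frac{|\cA|^2|\cM|}{X}.
$$
\end{prop}

\begin{proof}
By (P1), we have $|A|\ge2Y$. Let $\fm\in\cM'$. There are at most $Y$ residue classes modulo $\fm$. By the Cauchy--Schwarz inequality, the number of ordered pairs $(\alpha,\alpha')$ of distinct elements of $A$ with $\alpha-\alpha'\in\fm$ is at least
$$
\frac{|A|^2}{Y}-|A|\ge\frac{|A|^2}{2Y}.
$$
To each such triple $(\alpha,\alpha',\fm)$, we attach the element
$$
w=(\alpha-\alpha')\nu_{\fm}.
$$
It is nonzero, and it lies in $\cO_K$ because $\nu_{\fm}\in\fm^{-1}$. By (P2) and (P3), we have $\|w\|^n\le2^n\Delta X/Z$. Hence $w$ takes at most $6^n\Delta X/Z$ values by Lemma \ref{lembox}. Fix a value $w$ which is attached to the largest number of triples. By (P1), this number is at least
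$$
\frac{|A|^2|\cM'|}{2Y}\cdot\frac{Z}{6^n\Delta X}\ge
\frac{1}{2\cdot48^n\Delta^4}\cdot\frac{Z}{Y}\cdot\frac{|\cA|^2|\cM|}{X}.
$$

Let $S$ be the union of $S_0$ and the set of primes dividing the integral ideal $w\fb\fc$. The norm of this ideal is at most $2^n\Delta^2X$, which gives the bound for $|S|$. For each triple attached to $w$, the elements
$$
x_1=\frac{\alpha\nu_{\fm}}{w}\qquad\text{and}\qquad x_2=-\frac{\alpha'\nu_{\fm}}{w}
$$
are $S$-units with sum $1$. By (P4), distinct triples give distinct solutions.
\end{proof}

We now choose the sets $\cA$ and $\cM$. For a positive real number $y$, we call $K$ {\it $y$-admissible} if $K/\q$ is Galois, $K$ contains $\sqrt5$, and every rational prime $p$ with $y/2<p\le y$ is unramified in $K$ with residue degree at most $2$.

\begin{lem} \label{lemsmooth}
Fix real numbers $\theta,\gamma\in(0,1)$. Let $y$ be sufficiently large in terms of $\theta$ and $\gamma$, let $K$ be $y$-admissible, and put $\Lambda=ny^{\theta}\log y$. Then there are $\cA,\cM,X,Y,Z$ as above such that $|S_0|=o(ny)$ and
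$$
\begin{array}{ll}
\log|\cA|\ge(1-\theta-o(1))\Lambda, &\quad \log X=(2+o(1))\Lambda,\\[0.3em]
\log|\cM|\ge(\gamma(1-\theta)-o(1))\Lambda, &\quad \log Y=(2\gamma+o(1))\Lambda,\\[0.3em]
&\quad \log Z=(2\gamma+o(1))\Lambda.
\end{array}
$$
Here the estimates are for $y\to\infty$, and they are uniform in $K$.
\end{lem}

\begin{proof}
A prime $p\equiv2,3\pmod5$ is inert in $\q(\sqrt5)$. If moreover $y/2<p\le y$, then its residue degree in $K$ is exactly $2$. So $K$ has $n/2$ primes above $p$, each of norm $p^2$. Let $\cP_1$ and $\cP_2$ be the sets of primes of $K$ obtained in this way from $p\equiv2$ and from $p\equiv3\pmod5$, respectively. Each of the two progressions contains $(1+o(1))y/(8\log y)$ primes in the interval. Hence
$$
|\cP_i|=(1+o(1))\frac{ny}{16\log y}\qquad(i=1,2).
$$

Put $a=\lfloor ny^{\theta}\rfloor$ and $b=\lfloor\gamma a\rfloor$. Let $\cA$ be the set of products of $a$ distinct primes in $\cP_1$, and let $\cM$ be the set of products of $b$ distinct primes in $\cP_2$. Then $|S_0|\le n+|\cP_1|+|\cP_2|=o(ny)$, and \eqref{norms} holds with
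$$
X=y^{2a},\qquad Y=y^{2b},\qquad Z=(y/2)^{2b}.
$$
Since $\binom{m}{j}\ge(m/j)^j$ for $1\le j\le m$, and since $b\le a\le ny^{\theta}$, we have
$$
|\cA|\ge\left(\frac{y^{1-\theta}}{20\log y}\right)^{a}\quad\text{and}\quad
|\cM|\ge\left(\frac{y^{1-\theta}}{20\log y}\right)^{b}
$$
for large $y$. Finally, $a\log y=(1+o(1))\Lambda$ and $b\log y=(\gamma+o(1))\Lambda$, uniformly in $n$. This gives all the estimates.
\end{proof}

\begin{prop} \label{propadm}
Let $0<\theta_0<3-2\sqrt2$. If $y$ is sufficiently large in terms of $\theta_0$, then every $y$-admissible field $K$ with
$$
\log\Delta\le ny^{\theta_0}
$$
has a set $S$ of at most $ny$ places, containing the archimedean ones, such that $x_1+x_2=1$ has at least $\exp(ny^{\theta_0})$ solutions in $S$-units.
\end{prop}

\begin{proof}
Put $t=1-\theta_0$. Since $t>2\sqrt2-2$, we have $(2+t/2)t>2$. So we may fix $\gamma$ with $0<\gamma<t/2$ such that
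$$
\eta:=(2+\gamma)t-2>0.
$$
Apply Lemma \ref{lemsmooth} with this $\gamma$ and with $\theta=\theta_0$. Since $\Lambda=ny^{\theta_0}\log y$, both $n$ and $\log\Delta$ are $o(\Lambda)$, uniformly in $K$. Therefore
$$
\log\frac{|\cA|}{2^{n+1}\Delta Y}\ge(t-2\gamma-o(1))\Lambda>0
$$
for large $y$, and Proposition \ref{proptwo} applies. It gives a set $S$ with
$$
|S|\le|S_0|+O(\Lambda)=o(ny).
$$
The logarithm of the number of solutions in $S$-units is at least
$$
(2t+\gamma t-2-o(1))\Lambda=(\eta-o(1))\,ny^{\theta_0}\log y,
$$
which exceeds $ny^{\theta_0}$ for large $y$.
\end{proof}

\begin{thm} \label{thmtwo}
Let $\kappa>2+2\sqrt2$. For every sufficiently large integer $s$, there are a real multiquadratic field $K$ and a set $S$ of $s$ places of $K$, containing the archimedean ones, such that $x_1+x_2=1$ has at least
$$
\exp\left(\frac{s}{(\log s)^{\kappa}}\right)
$$
solutions in $S$-units. In particular, $u(r)\ge\exp(r/(\log r)^{\kappa})$ for all sufficiently large $r$, and $\log u(r)=r^{1+o(1)}$.
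\end{thm}

\begin{proof}
Fix $\lambda$ with $3+2\sqrt2<\lambda<\kappa+1$, and put $\theta_0=1/\lambda$. Then $\theta_0<3-2\sqrt2$. For a large integer $d$, we define
$$
K=\q(\sqrt{q_1},\sqrt{q_2},\dots,\sqrt{q_d})\qquad\text{and}\qquad y=\left(d(\log d)^2\right)^{\lambda}.
$$
The field $K$ is totally real and Galois of degree $n=2^d$. It contains $\sqrt5$ and is unramified outside $q_1,\dots,q_d$. Every element of its Galois group has order at most $2$, so every residue degree is at most $2$. Since $q_d<y/2$ for large $d$, the field $K$ is $y$-admissible. By \eqref{disc},
$$
\log\Delta\le nd(\log d)^2=ny^{\theta_0}
$$
for large $d$. Hence Proposition \ref{propadm} gives a set of at most
$$
s_d:=2^d\left(d(\log d)^2\right)^{\lambda}
$$
places for which there are at least $\exp(2^dd(\log d)^2)$ solutions.

Now let $s$ be large, and choose $d$ with $s_d\le s<s_{d+1}$. We enlarge the above set to a set $S$ of exactly $s$ places, which loses no solutions. Since $s_{d+1}/s_d\to2$, we have $s\le3s_d$. We also have $d\le\log_2s$. Therefore the logarithm of the number of solutions is at least
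$$
2^dd(\log d)^2=\frac{s_d}{(d(\log d)^2)^{\lambda-1}}\ge\frac{s}{(\log s)^{\kappa}}
$$
for large $s$, because $\lambda-1<\kappa$.

The group of $S$-units is a subgroup of $\rr^{\times}$ of rank $s-1$, so the lower bound for $u(r)$ follows by taking $s=r$. The last assertion follows from this and from the bound $u(r)\le2^{16r+8}$ of \cite{bs}.
\end{proof}

\begin{rmk}
The degree of $K$ grows with $s$, so Theorem \ref{thmtwo} does not contradict the conjecture of \cite{est} over $\q$. It shows that no bound of that strength holds uniformly in the field. In fact, the examples have at least $\exp(n\log_2n)$ solutions and $s=n^{1+o(1)}$. So there are no constants $C>1$ and $\delta>0$ for which the number of solutions is always at most $C^{[K:\q]}\exp(s^{1-\delta})$.
\end{rmk}

\begin{rmk}
The same lower bound holds for the number of $j$-invariants of elliptic curves over a suitable field $K$ with good reduction outside a suitable set of $s$ places. To see this, apply Theorem \ref{thmtwo} with $\lfloor s/2\rfloor$ in place of $s$ and with a slightly smaller $\kappa$, and add to $S$ the primes above $2$. There are at most $n\le s/2$ of them. Each solution $(x_1,x_2)$ gives a Legendre curve $V^2=T(T-1)(T-x_1)$ whose discriminant $16x_1^2x_2^2$ is an $S$-unit. At most six solutions give the same $j$-invariant.
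\end{rmk}

\section{Unit equations in four or more variables}

In this section, we determine the order of $\log u_k(r)$ for every $k\ge4$. For this, we need $y$-admissible fields of unbounded degree and bounded root discriminant, with $y$ fixed. They are obtained by cutting a tower in the manner of Hajir, Maire and Ramakrishna \cite{hmr}. Towers with residue degrees at most two were used by Sawin \cite{saw} for the unit distance problem. We recall the construction.

\begin{lem} \label{lemtower}
There is an absolute constant $C$ such that, for every sufficiently large $y$ and every $j\ge1$, there is a totally real $y$-admissible field of degree $n=2^j$ with $\log\Delta\le Cn\sqrt y\log y$.
\end{lem}

\begin{proof}
Put $d=\lceil3\sqrt y\rceil$, so that $q_d<y/2$ for large $y$. Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\q$ which is unramified outside $q_1,\dots,q_d$. The Frattini quotient of $G$ corresponds to $\q(\sqrt{q_1},\dots,\sqrt{q_d})$, so $G$ has generator rank $d$. By a theorem of Shafarevich, the relation rank of $G$ exceeds its generator rank by at most $1$ (see \cite[Chapter 11]{ko}).

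For each prime $p$ with $y/2<p\le y$, choose a Frobenius element $\varphi_p\in G$. Let $H$ be the quotient of $G$ by the closed normal subgroup generated by the elements $\varphi_p^2$. These elements lie in the Frattini subgroup. Hence $H$ has generator rank $d$ and relation rank at most $d+1+y$, which is less than $d^2/4$ for large $y$. By the theorem of Golod and Shafarevich, a finite $2$-group of generator rank $d$ has relation rank greater than $d^2/4$ (see \cite[Chapter 7]{ko}). So $H$ is infinite.

As $H$ is an infinite pro-$2$ group, it has an infinite descending chain of open normal subgroups, each of index $2$ in the previous one, starting from the subgroup which fixes $\sqrt5$. Their fixed fields are $y$-admissible and have the degrees $2,4,8,\dots$. The bound for the discriminant follows from \eqref{disc}.
\end{proof}

\begin{lem} \label{lemlift}
For any $k\ge2$ and $r\ge0$, we have $u_{k+1}(r+2)\ge u_k(r)$.
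\end{lem}

\begin{proof}
Take a group $\Gamma$ of rank at most $r$ with $u_k(r)$ nondegenerate solutions. If $(x_1,\dots,x_k)$ is one of them and $I\subseteq\{1,\dots,k\}$, then $t\sum_{i\in I}x_i+1-t$ is a nonzero polynomial in $t$. Choose $t\ne0$ which is not a root of any of these finitely many polynomials. Then the tuples $(tx_1,\dots,tx_k,1-t)$ are distinct nondegenerate solutions in the group generated by $\Gamma$, $t$ and $1-t$.
\end{proof}

In the next proposition, $\cA,\cM,X,Y,Z$ and $S_0$ are as in \eqref{norms}, and $A,\cM',\nu_{\fm}$ are as in (P1)--(P4).

\begin{prop} \label{propfour}
Assume that $|A|^2\ge256Y$ and $Z>\sqrt\Delta$. Then
$$
u_4(|S_0|+2)\ge\min\left(|A|,\ \frac{1}{4\cdot12^n\Delta}\cdot\frac ZY\cdot\frac{|A|^4|\cM'|}{X}\right).
$$
\end{prop}

\begin{proof}
Let $\fm\in\cM'$. No element of $A$ lies in $\fm$. Otherwise $\fm$ would divide $\fa\fb$ for some $\fa\in\cA$, and hence it would divide $\fb$, whereas $N\fm\ge Z>\sqrt\Delta\ge N\fb$.

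Let $E_2$ be the number of pairs in $A^2$ which are congruent modulo $\fm$, and let $E_4$ be the number of quadruples $(\alpha_1,\dots,\alpha_4)\in A^4$ such that
\begin{equation} \label{four}
\sigma:=\alpha_1+\alpha_2-\alpha_3-\alpha_4\in\fm.
\end{equation}
Any two congruent pairs $(\alpha_1,\alpha_3)$ and $(\alpha_2,\alpha_4)$ give such a quadruple, so $E_4\ge E_2^2$. By the Cauchy--Schwarz inequality, $E_4\ge|A|^4/Y\ge256|A|^2$. We call a quadruple {\it good for $\fm$} if it satisfies \eqref{four} and $\{\alpha_1,\alpha_2\}\cap\{\alpha_3,\alpha_4\}=\emptyset$. The number of quadruples which satisfy \eqref{four} and are not good is at most
$$
4|A|E_2\le4|A|\sqrt{E_4}\le E_4/4.
$$
So at least $|A|^4/(2Y)$ quadruples are good for $\fm$.

For a good quadruple, no nonempty proper subsum of $\sigma$ vanishes. This is clear for one term, and for two terms of opposite signs. The sum of two elements of $A$ is nonzero by (P2). If a subsum of three terms vanished, then the fourth term would lie in $\fm$.

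First, assume that for some $\fm\in\cM'$, at least $|A|^4/(4Y)$ good quadruples have $\sigma=0$. Since $|A|^4/(4Y)\ge|A|^2$, at least $|A|$ of them have the same $\alpha_4$. These give distinct nondegenerate solutions
$$
\left(\frac{\alpha_1}{\alpha_4},\ \frac{\alpha_2}{\alpha_4},\ -\frac{\alpha_3}{\alpha_4}\right)
$$
of the equation in three variables in $S_0$-units. Hence $u_4(|S_0|+2)\ge|A|$ by Lemma \ref{lemlift}.

In the remaining case, for every $\fm\in\cM'$, at least $|A|^4/(4Y)$ good quadruples have $\sigma\ne0$. To each of them, we attach the nonzero element $w=\sigma\nu_{\fm}$ of $\cO_K$. Since $\|w\|^n\le4^n\Delta X/Z$, it takes at most $12^n\Delta X/Z$ values by Lemma \ref{lembox}. So some value $w$ is attached to at least
$$
\frac{|A|^4|\cM'|}{4Y}\cdot\frac{Z}{12^n\Delta X}
$$
tuples $(\alpha_1,\dots,\alpha_4,\fm)$. Each of them gives a nondegenerate solution
$$
\frac{\nu_{\fm}}{w}\,(\alpha_1,\ \alpha_2,\ -\alpha_3,\ -\alpha_4)
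$$
of the equation in four variables. By (P4), these solutions are distinct, and all their coordinates lie in one coset of the group of $S_0$-units. This coset generates a group of rank at most $|S_0|$, and the proposition follows.
\end{proof}

\begin{thm} \label{thmfour}
There is an absolute constant $c>0$ such that, for every $k\ge4$, we have
$$
u_k(r)\ge\exp(cr)
$$
whenever $r$ is sufficiently large in terms of $k$. In particular, $\log u_k(r)$ has the exact order $r$ for each fixed $k\ge4$.
\end{thm}

\begin{proof}
Let $y$ be a large integer, and let $K$ be any of the fields in Lemma \ref{lemtower}. Apply Lemma \ref{lemsmooth} with $\theta=0.52$ and $\gamma=0.4$. Since $\theta>1/2$, both $n$ and $\log\Delta$ are $o(\Lambda)$ as $y\to\infty$, uniformly in $n$. By (P1),
$$
\log|A|\ge(0.48-o(1))\Lambda\quad\text{and}\quad\log|\cM'|\ge(0.192-o(1))\Lambda.
$$
Both $\log Y$ and $\log Z$ are $(0.8+o(1))\Lambda$. So the assumptions of Proposition \ref{propfour} hold for large $y$. Since $4\cdot0.48+0.192-2=0.112$, we obtain
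$$
\log u_4(|S_0|+2)\ge(0.112-o(1))\Lambda.
$$
All estimates are uniform in $n$. Therefore we may fix $y$ so that
$$
u_4(ny)\ge e^n\qquad\text{for all } n=2,4,8,\dots.
$$
For $r\ge2y$, choose such an $n$ with $ny\le r<2ny$. This gives $u_4(r)\ge\exp(r/(2y))$. By Lemma \ref{lemlift}, $u_k(r)\ge u_4(r-2(k-4))$, so the first assertion holds with $c=1/(4y)$. The second follows from the upper bound in \cite{ess}.
\end{proof}

\begin{rmk}
By Lemma \ref{lemlift}, the lower bound of Theorem \ref{thmtwo} also holds for $u_3(r)$. We do not know whether $u(r)$ and $u_3(r)$ grow exponentially. By Proposition \ref{propadm}, we would have $u(r)\ge\exp(cr)$ for infinitely many $r$ if, for some $\theta_0<3-2\sqrt2$ and arbitrarily large $y$, there were $y$-admissible fields of unbounded degree with $\log\Delta\le ny^{\theta_0}$. Lemma \ref{lemtower} provides such fields only for $\theta_0>1/2$.
\end{rmk}

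\section{Unit equations in positive characteristic}

In this section, we show that the equation in two variables can have exponentially many solutions in every positive characteristic. Let $p$ be a prime, and let $\Gamma$ be a finitely generated subgroup of the multiplicative group of a field of characteristic $p$. If $(x_1,x_2)$ is a solution of $x_1+x_2=1$ in $\Gamma$, then so is $(x_1^p,x_2^p)$. We call a solution {\it primitive} if it does not lie in $\Gamma^p\times\Gamma^p$. We write $u^{(p)}(r)$ for the largest number of primitive solutions over all such $\Gamma$ of rank at most $r$. The theorem of Koymans and Pagano \cite{kp} implies that $\log u^{(p)}(r)=O(r)$.

For a divisor $D$ of a function field $F$, the Riemann--Roch space of $D$ is denoted by $L(D)$. We identify a finite set of places with the sum of its elements.

\begin{prop} \label{propff}
Let $F$ be a global function field of characteristic $p$ with constant field $\ff_q$ and class number $h$. Let $\cP_1$ and $\cP_2$ be disjoint sets, each consisting of $m$ places of degree one. Let $a$ and $b$ be integers such that $1\le b\le a\le m$ and $\binom ma\ge2hq^b$. Then
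$$
u^{(p)}(2m+a)\ge\frac{1}{2h^3q^{a+1}}\binom ma^2\binom mb.
$$
\end{prop}

\begin{proof}
The divisors of a given degree fall into $h$ classes. So there are a family $\cA'$ of at least $\binom ma/h$ linearly equivalent subsets of $\cP_1$ of size $a$, and a family $\cM'$ of at least $\binom mb/h$ linearly equivalent subsets of $\cP_2$ of size $b$. Fix $D_0\in\cA'$ and $M_0\in\cM'$. For $D\in\cA'$ and $M\in\cM'$, choose $\alpha_D,\nu_M\in F^{\times}$ such that
$$
\dv\alpha_D=D-D_0\qquad\text{and}\qquad\dv\nu_M=M_0-M.
$$

Let $M\in\cM'$. The functions $\alpha_D$ are regular at the places in $M$, and their values at these places form a vector in $\ff_q^b$. Since $|\cA'|\ge2q^b$, there are at least $|\cA'|^2/(2q^b)$ ordered pairs $D\ne D'$ which give the same vector. For each such triple $(D,D',M)$, the function
$$
w=(\alpha_D-\alpha_{D'})\nu_M
$$
is a nonzero element of $L(D_0-M_0)$. This space has dimension at most $a-b+1$. Hence some $w$ is attached to at least $|\cA'|^2|\cM'|/(2q^{a+1})$ triples.

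Write $\dv w=M_0-D_0+E$, where $E$ is an effective divisor of degree $a-b$. Let $S$ be the union of $\cP_1$, $\cP_2$ and the support of $E$. The group $\Gamma$ of $S$-units is finitely generated, of rank less than $2m+a$. Each triple attached to $w$ gives the solution
$$
x_1=\frac{\alpha_D\nu_M}{w},\qquad x_2=-\frac{\alpha_{D'}\nu_M}{w},
$$
for which $\dv x_1=D-M-E$ and $\dv x_2=D'-M-E$. So the solution lies in $\Gamma$ and determines the triple. It is primitive, because $\dv(x_1/x_2)=D-D'$ has a coefficient equal to $1$.
\end{proof}

\begin{thm} \label{thmff}
For every prime $p$, there is a constant $c_p>0$ such that
$$
u^{(p)}(r)\ge\exp(c_pr)
$$
for all sufficiently large $r$. In particular, $\log u^{(p)}(r)$ has the exact order $r$.
\end{thm}

\begin{proof}
Put $C=2^6\cdot60^{48}$. Fix a power $\ell$ of $p$ with $\ell\ge2C$, and put $q=\ell^2$. Let $n=\ell^i$ with $i\ge1$. Garcia and Stichtenoth constructed in \cite{gs} a function field $F$ with constant field $\ff_q$ which has genus $g\le n$ and at least $(\ell-1)n$ places of degree one. By the theorem of Weil, its class number satisfies
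$$
h\le(1+\ell)^{2g}\le(2\ell)^{2n}.
$$
We take
$$
m=\lceil\ell n/3\rceil,\qquad a=20n,\qquad b=8n.
$$
Then $a\le m$ and $2m\le(\ell-1)n$. Furthermore, $\binom ma\ge(\ell/60)^{20n}$ and $\binom mb\ge(\ell/60)^{8n}$. Since $\ell^2\ge8\cdot60^{20}$, we have
$$
\binom ma\ge8^n\ell^{18n}\ge2hq^b.
$$
As $2m+a\le2\ell n$, Proposition \ref{propff} gives
$$
u^{(p)}(2\ell n)\ge\frac{(\ell/60)^{48n}}{2\,(2\ell)^{6n}\,\ell^{40n+2}}
=\frac{1}{2\ell^2}\left(\frac{\ell^2}{C}\right)^{n}\ge\ell^{\,n-2}\ge e^n.
$$
For $r\ge2\ell^2$, choose $i$ so that $2\ell n\le r<2\ell^2n$. The lower bound follows with $c_p=1/(2\ell^2)$, and the last assertion follows from \cite{kp}.
\end{proof}

\end{document}
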